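\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
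\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\ho}{\mathbin{\widehat{\otimes}}}
\newcommand{\tH}{\tilde{H}}
\newcommand{\tU}{\tilde{U}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\la}{\mathrm{la}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\VZ}{\mathrm{VZ}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Capelli}{Cap}

\title[Annihilators of completed cohomology]{Annihilators of the locally analytic completed cohomology of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For any Shimura variety and any degree $i$ below the middle, we show that the locally analytic completed cohomology in degree $i$ is annihilated by an explicit ideal of the universal enveloping algebra, defined by the Schubert varieties of dimension $i$. We also determine, for each infinitesimal character, a degree below which it cannot occur. Both results come from an integral Kodaira vanishing theorem for the Hodge--Tate lattice.
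\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

Fix a prime $p$, a Shimura datum $(G,X)$ with $\dim_{\mathbb C}X=d$, and a tame level $K^p$. Emerton's completed cohomology is
\[
 \tH^i=\varprojlim_n\varinjlim_{K_p}H^i(\Sh_{K^pK_p}(\mathbb C),\Z/p^n).
\]
Let $C$ be the completion of $\overline{\Q}_p$, and let $\tH^{i,\la}_C$ be the space of locally analytic vectors in $\tH^i_C=\tH^i\ho_{\Z_p}C$. It is a module over $U(\fg)$, where $\fg=\Lie G_C$. Lan and Pan \cite[Thms.~1.1.2 and 6.1.3]{LP} proved that no sufficiently regular infinitesimal character occurs in it when $i<d$. Their theorem concerns only the center of $U(\fg)$, and it gives the same bound in all degrees below $d$. They suggested that both restrictions could be lifted. We lift them here, for all Shimura varieties.

Fix $\iota\colon\mathbb C\cong C$. The Hodge--Tate period morphism takes values in a flag variety $\Fl=G_C/P$ of dimension $d$. Write $\fp=\fm\oplus\fn$ for the Levi decomposition of $\Lie P$, and $Z_\fg$, $Z_\fm$ for the centers of $U(\fg)$, $U(\fm)$. The action of $U(\fg)$ on $\tH^{i,\la}_C$ extends to $\tU=U(\fg)\otimes_C Z_\fm$. For $x\in\Fl(C)$, let $\fp_x$ be its stabilizer in $\fg$ and $\fn_x$ the corresponding conjugate of $\fn$. Then
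\[
 \Delta_x=U(\fg)/\fn_xU(\fg)
\]
is a right $\tU$-module, on which $Z_\fm\cong Z(U(\fp_x/\fn_x))$ acts by left multiplication. Choose a Borel subgroup $B$ of $G_C$, let $\Fl_{\le i}$ be the union of its orbits of dimension at most $i$, and put
\[
 \cR_i=\{u\in\tU : 1\cdot u=0\text{ in }\Delta_x\text{ for all }x\in\Fl_{\le i}(C)\}.
\]

\begin{theorem}\label{thm-ideal}
For $0\le i<d$, the right ideal $\cR_i$ annihilates $\tH^{i,\la}_C$. In particular, so does the two-sided ideal of $U(\fg)$ generated by
\[
 \bigcap_{x\in\Fl_{\le i}(C)}\fn_xU(\fg).
\]
\end{theorem}

No power of the ideal is needed. To judge its strength, we compare with classical cohomology. Fix a Cartan subalgebra $\fh\subset\fm$, with Weyl groups $W_\fm\subset W_\fg$. Let $\VZ_k\subset\fh^*/W_\fg=\Spec Z_\fg$ be the union of the images of the affine spaces $\rho_\fl+(\fl/[\fl,\fl])^*$, where $\fl\supset\fh$ runs over the Levi subalgebras with $\dim(\fl\cap\fn)\ge k$. By Matsushima's formula and Vogan--Zuckerman \cite{VZ}, if an irreducible automorphic local system on a compact Shimura variety has cohomology in degree $d-k$, then its infinitesimal character lies in $\VZ_k$. By the \emph{support} of a module over $Z_\fg$ or $Z_\fm$ we mean the zero locus of its annihilator. We identify $\fg^*$ with $\fg$, and put
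\[
 \Fl^\xi=\{x:\xi\in\fp_x\},\qquad \fg_{\ge k}=\{\xi\in\fg:\dim\Fl^\xi\ge k\}.
\]

\begin{corollary}\label{cor-size}
Let $1\le k\le d$.
\begin{enumerate}
\item The associated variety of the annihilator of $\tH^{d-k,\la}_C$ in $U(\fg)$ lies in $\fg_{\ge k}$, which has codimension at least $3k$.
\item The support of $\tH^{d-k,\la}_C$ in $\Spec Z_\fg$ has dimension at most $\dim\VZ_k$.
\item The dual of $\tH^{d-k}[1/p]$ has codimension at least $3k$ over $\Z_p[[K_p]][1/p]$, for every compact open $K_p\subset G(\Q_p)$.
\end{enumerate}
\end{corollary}

All three bounds are attained by products of modular curves, by the K\"unneth formula. For ball quotients, and for Hilbert and quaternionic Shimura varieties, we obtain the full Vogan--Zuckerman bound.

\begin{corollary}\label{cor-proj}
Suppose that $\Fl=\prod_\tau\PP^{n_\tau}$. Then the support of $\tH^{d-k,\la}_C$ in $\Spec Z_\fg$ is contained in $\VZ_k$, for $1\le k\le d$. If all $n_\tau$ are $1$, then $\prod_{\tau\in S}\mathfrak{sl}_{2,\tau}\subset U(\fg)$ annihilates $\tH^{i,\la}_C$ for every set $S$ of $i+1$ indices.
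\end{corollary}

Our second theorem gives a numerical criterion in general. Let $\Psi$ be the set of the $d$ roots of $\fg/\fp$, and let $\Lambda$ be the weight lattice of $[\fg,\fg]$. Identify $\Spec Z_\fm$ with $\fh^*/W_\fm$ by the Harish-Chandra isomorphism followed by translation by $\frac12\sum_{\beta\in\Psi}\beta$. Call $\nu\in\Lambda$ \emph{ample} if it is $W_\fm$-invariant and $(\nu,\beta^\vee)>0$ for all $\beta\in\Psi$. For $\lambda\in\fh^*$, put
\begin{equation}\label{eq-delta}
 \delta(\lambda)=\min_\nu\ \#\{\beta\in\Psi:(\lambda,\beta^\vee)\in\Z,\ 0<(\lambda,\beta^\vee)<(\nu,\beta^\vee)\},
\end{equation}
where $\nu$ runs over the ample weights with $(\lambda-\nu,\beta^\vee)\ne0$ for all $\beta\in\Psi$. This is a sum over the simple factors of $\fg$. On a simply laced factor, let $j$ be the least positive integer that is not among the numbers $(\lambda,\beta^\vee)$. Then $\delta(\lambda)$ counts the $\beta$ with $(\lambda,\beta^\vee)\in\{1,\dots,j-1\}$.

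\begin{theorem}\label{thm-delta}
For $1\le k\le d$, the set $\Theta_k=\{\lambda:\delta(\lambda)\ge k\}$ is a finite union of affine subspaces, and a power of its ideal in $Z_\fm$ annihilates $\tH^{d-k,\la}_C$. In particular, the character $\lambda$ of $Z_\fm$ does not occur in $\tH^{i,\la}_C$ for $i<d-\delta(\lambda)$.
\end{theorem}

\begin{remark}
The smallest ample weight has pairing $2$ with $\beta^\vee$ when $\beta\in\Psi$ is a short root of a factor of type B or C, and pairing $1$ otherwise. Hence $\delta(\lambda)=0$ exactly when $\lambda$ is $\mu_h^\iota$-sufficiently regular in the sense of \cite[Def.~5.1.5]{LP}, and the case $k=1$ is \cite[Thm.~6.1.3]{LP}. The cases $k>1$ supply the degree-by-degree notion of regularity anticipated in \cite[Rem.~1.1.4]{LP}. Our proof of Theorem \ref{thm-delta} needs neither a case-by-case analysis nor a computer.
\end{remark}

\begin{remark}
The closest work to Theorem \ref{thm-ideal} is Pan's \cite{Pan26}, which treats Hilbert modular varieties. He shows that $\tH^{i,\la}$ has a finite filtration such that, on each graded piece, at least $d-i$ of the algebras $U(\mathfrak{sl}_{2,\tau})$ act through finite-dimensional quotients. He deduces the codimension bound $3(d-i)$ in that case. By Corollary \ref{cor-proj}, one can arrange that these $\mathfrak{sl}_{2,\tau}$ act by zero. Jiang and Pan \cite{JP} prove a vanishing theorem of a different kind for the same varieties, in terms of Hecke eigenvalues. Corollary \ref{cor-size}(3) gives, after inverting $p$, a strong form of the codimension inequality conjectured by Calegari and Emerton \cite{CE}. Hansen and Johansson \cite{HJ} proved the integral bound $k$ for semisimple groups of pre-abelian type.
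\end{remark}

\begin{remark}
The statement one would most like is that the support of $\tH^{d-k,\la}_C$ always lies in $\VZ_k$. We prove this only in the situation of Corollary \ref{cor-proj}. It also holds when $k=1$ and $\fg$ is simply laced, by \cite{LP}. In general our locus has the expected dimension, but it can have extra components. In particular, we do not remove the value $2$ for short roots in types B and C.
\end{remark}

\subsection{Overview of the proof}

By the work of Pan \cite{Pan22} and Rodr\'iguez Camargo \cite{RC}, $\tH^{i,\la}_C$ is the cohomology of a sheaf of functions $\cO^\la$ at infinite level, which is killed by $\fn_x$ above $x$. An element of $\cR_i$ therefore maps $\cO^\la$ into the functions that vanish above $\Fl_{\le i}$. Theorem \ref{thm-ideal} thus reduces to a Lefschetz theorem: a class of degree $i$ that vanishes above $\Fl_{\le i}$ is zero.

Kodaira vanishing gives such a statement for complete intersections of dimension $i$. The variety $\Fl_{\le i}$ is usually not one. However, a torus contracts a general complete intersection into arbitrarily small neighborhoods of it. To pass to the limit, we need a Kodaira vanishing with no loss of powers of $p$, simultaneously for all translates of an integral model of $\Fl$. The rational statement of \cite{LP} does not provide this. We show, using a theorem of Witaszek, that each of these integral structures comes from a semiample model at finite level. Bhatt's vanishing theorem then applies to it directly. A Frobenius argument extends the result to all ample line bundles on $\Fl$. Theorem \ref{thm-delta} follows by translating across one wall at a time, at the cost of one degree per wall.

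Several ideas are borrowed. The use of Bhatt's theorem together with translation functors is due to Lan and Pan. Approximating Hodge--Tate sections at finite level goes back to Scholze \cite{Sch15}, and contraction along Bruhat cells is central to the work of Boxer and Pilloni \cite{BP}. The Frobenius argument follows Arapura \cite{Ara}. The wall-crossing estimate is modeled on \cite{BB,BeG}.

Section \ref{sec-towers} recalls what we need about towers of Shimura varieties. Section \ref{sec-kodaira} contains the geometry and Section \ref{sec-lie} the Lie theory. They are combined in Section \ref{sec-final}.

\subsection*{Notation and conventions}

Almost mathematics is with respect to the maximal ideal of $\cO_C$. We write $\omega$ for the \emph{anticanonical} bundle of $\Fl$ or of a smooth model of it. Equivariant bundles on $\Fl$ are equivariant for the simply connected cover of $G_C^{\mathrm{der}}$, unless stated otherwise. Thus the ample line bundles are the bundles $\cL_\nu$ attached to ample weights $\nu$.

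\section{Geometric Sen theory for towers of Shimura varieties}\label{sec-towers}

\subsection{Differential operators on the flag variety}

Let $\cO_\Fl\otimes U(\fg)$ be the sheaf of algebras in which $[l,f]=l(f)$ for $l\in\fg$ and $f\in\cO_\Fl$. Let $\cD$ be its quotient by the two-sided ideal generated by the bundle $\fn^0$ with fibers $\fn_x$. As a left $\cO_\Fl$-module, $\cD$ is an increasing union of vector bundles, and
\[
 \gr\cD=\Sym\bigl((\cO_\Fl\otimes\fg)/\fn^0\bigr).
\]
Its fiber at $x$ is $\Delta_x$. There is a homomorphism $\tU\to H^0(\Fl,\cD)$ whose value at $x$ is $u\mapsto1\cdot u$. The image of $Z_\fm$ is central. With our normalization, $Z_\fg$ acts through $Z_\fm$ via the natural map $\fh^*/W_\fm\to\fh^*/W_\fg$. See \cite[Sec.~4.4]{LP}.

\subsection{Towers}

Let $K=K^pK_p$ be neat. Choose a smooth projective toroidal compactification $\Sh_K^{\mathrm{tor}}$ with normal crossings boundary, defined over the reflex field, and let $\Omega$ be its log canonical bundle. Pulling back the cone decomposition to the levels $K'=K^pK_p'\subset K$ gives log adic spaces $\cS_{K'}$ over $C$. Their limit $\cS_\infty$ is a pro-Kummer \'etale torsor over $\cS_K$ under a quotient $\widetilde K_p$ of $K_p$. We call it a \emph{tower}. One tower \emph{dominates} another if it is obtained by shrinking $K_p$ and refining the cone decomposition.

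Cohomology of $\cS_\infty$ or $\cS_K$ means pro-Kummer \'etale cohomology. Cohomology of the underlying spectral space $|\cS_\infty|$ is ordinary sheaf cohomology. Let $\cO^\la\subset\hO$ be the sheaf on $|\cS_\infty|$ of locally analytic sections. Write the space of locally analytic functions on $\widetilde K_p$ as a union of unitary Banach representations $\mathscr C_r$.

\begin{theorem}[Rodr\'iguez Camargo, Lan--Pan]\label{thm-known}
Every tower has the following properties, compatibly with domination.
\begin{enumerate}
\item There is a $K_p$-equivariant morphism of ringed sites $\pi_\HT\colon(\cS_\infty,\hO^+)\to(\Fl^{\mathrm{an}},\cO^+)$, and $\pi_\HT^*\omega\cong\Omega\otimes\hO$.
\item There are almost isomorphisms
\begin{align*}
 H^i(\cS_\infty,\hO^+)&\cong\tH^i\ho\cO_C,\\
 H^i(\cS_\infty,\hO^+/p^n)&\cong\varinjlim_{K'}H^i(\Sh_{K'}(\mathbb C),\Z/p^n)\otimes\cO_C.
\end{align*}
\item The sheaf $\cO^\la$ is a module over $\pi_\HT^{-1}\cD$. The natural map $H^i(|\cS_\infty|,\cO^\la)\to H^i(\cS_\infty,\hO)=\tH^i_C$ is injective, with image $\tH^{i,\la}_C$.
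\item Let $\cE$ be a $G^{\mathrm{ad}}_C$-equivariant vector bundle on $\Fl$, and let $\cE_K$ be the descent of $\pi_\HT^*\cE$ to $\cS_K$. Then
\[
 H^i(|\cS_\infty|,\cO^\la\otimes\cE)\cong\varinjlim_rH^i(\cS_K,\mathscr C_r\ho\cE_K).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
For (1), see \cite[Thm.~4.2.3 and Rem.~4.2.5]{LP}. For (2), see \cite[Sec.~6.1]{RC}. For (3), see \cite[Thm.~6.2.6 and Cor.~6.2.13]{RC} and \cite[Thm.~4.2.7]{LP}. The map in (4) sends a locally analytic section to its orbit map, so it is natural in $\cE$. By d\'evissage, we may assume that $\cE$ comes from a representation of the Levi quotient. Then $\cO^\la\otimes\cE$ is the pullback of an automorphic bundle, and the claim follows from \cite[Thm.~4.3.2]{LP} and the projection formula, as in the proof of \cite[Cor.~4.3.3]{LP}.
\end{proof}

\section{Almost Kodaira vanishing for the Hodge--Tate lattice}\label{sec-kodaira}

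\subsection{Semiample models}

Let $F\subset C$ be a finite extension of $\Q_p$ that contains the reflex field and splits $G$. Let $\mathcal G$ be a split reductive model of $G^{\mathrm{ad}}$ over $\cO_F$. After conjugation, we may assume that $B$ and $P$ come from $\mathcal G$ and contain a common split maximal torus $H$. This gives a smooth model $\fF_0$ of $\Fl$ over $\cO_F$. We call its translates by $G^{\mathrm{ad}}(F)$ \emph{standard models}.

For a standard model $\fF$, composing $\pi_\HT$ with specialization gives a morphism from $(\cS_\infty,\hO^+)$ to the formal completion of $\fF$. We write $\cE^+$ for the pullback of a vector bundle $\cE$ on $\fF$. The same notation is used for lattices defined by other integral models.

\begin{lemma}\label{lem-model}
Let $\fF$ be a standard model. Every tower is dominated by one, with bottom level $K$, that has the following property. There are a finite extension $F'/F$, a flat projective model $\fY$ of $\Sh^{\mathrm{tor}}_K$ over $\cO_{F'}$, and a semiample line bundle $\fL$ on $\fY$ extending $\Omega$, such that $\fL^+=\omega^+$ inside $\Omega\otimes\hO$.
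\end{lemma}

\begin{proof}
Choose sections $s_0,\dots,s_N$ generating $\omega$ on $\fF$. View them as sections of $\Omega\otimes\hO$ on $\cS_\infty$, where they generate $\omega^+$.

Let $x\in|\cS_\infty|$ have rank one, and trivialize $\Omega$ near $x$ by an algebraic section. Let $\mathcal H(x)$ be the completed union of the residue fields of the images of $x$ at finite level. The value of $s_j$ at a log geometric point above $x$ lies in the completed algebraic closure of $\mathcal H(x)$, and it is Galois invariant. By the Ax--Sen--Tate theorem \cite{Ax}, it lies in $\mathcal H(x)$. The values of the rational functions on the varieties $\Sh^{\mathrm{tor}}_{K',F'}$ that are regular at $x$ are dense in $\mathcal H(x)$, as $K'$ and $F'$ vary. So there are rational sections $t_j$ of $\Omega$ on one such variety with
\[
 |t_j-s_j|(x)<|p|\max_l|s_l|(x)\qquad(0\le j\le N).
\]
This inequality persists at every specialization of $x$. Hence $t_j\equiv s_j\pmod{p\omega^+}$ on a neighborhood of each such specialization. Every point of $|\cS_\infty|$ is a specialization of a rank one point.

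The space $|\cS_\infty|$ is quasi-compact, and it is the limit of the spaces underlying the analytifications of the $\Sh^{\mathrm{tor}}_{K',F'}$. We therefore obtain one pair $(K',F')$, a finite cover of $\Sh^{\mathrm{tor,an}}_{K',F'}$ by quasi-compact opens $U_a$, and sections $t_{a,j}\in\Omega(U_a)$ with $t_{a,j}\equiv s_j\pmod{p\omega^+}$. Take $K'$ as the new bottom level, refine its cone decomposition to a smooth one, and pull back these data. After refining the cover, we may assume that for each $a$ one of the $t_{a,j}$, say $e_a$, generates $\omega^+$ above $U_a$.

The bounds defining $\cO^+$ can be checked after pullback to $\cS_\infty$. So $t_{a,j}/e_a\in\cO^+(U_a)$, and on $U_a\cap U_b$ we have
\[
 e_a/e_b\in(\cO^+)^\times,\qquad (t_{a,j}-t_{b,j})/e_a\in p\cO^+.
\]
By Raynaud's theory, there is a normal flat projective model $\fY$ such that the $U_a$ come from an open cover of its formal completion. By normality, the functions just listed are regular on this formal scheme. The $e_a/e_b$ define a line bundle on it. This algebraizes to a line bundle $\fL$, with generic fiber $\Omega$ by GAGA, and $\fL^+=\omega^+$. For each $j$, the $t_{a,j}$ glue to a global section of $\fL/p$, and these sections generate $\fL/p$.

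Thus $\fL$ is semiample on the special fiber. It is semiample on the generic fiber because $\Omega$ is the pullback of an ample bundle on the minimal compactification \cite[Prop.~3.3.5]{LP}. By Witaszek's theorem \cite[Thm.~1.2]{Wit}, a line bundle on a proper $\cO_{F'}$-scheme that is semiample on both fibers is semiample.
\end{proof}

\subsection{Vanishing theorems}

We use Bhatt's theorem \cite[Sec.~11.2]{Bha} in the form given in \cite[Cor.~2.1.2]{LP}.

\begin{theorem}[Bhatt]\label{thm-bhatt}
Let $\mathfrak X$ be a flat projective $\cO_C$-scheme of relative dimension $d$, with an ample line bundle $\mathfrak A$. Let $j$ be the inclusion of a smooth open subvariety of $\mathfrak X_C$, and let $\mathbb L$ be an $\mathbb F_p$-local system of finite rank on that subvariety. Then the \'etale cohomology of the adic generic fiber with coefficients in $(Rj_*\mathbb L)^{\mathrm{an}}\otimes_{\mathbb F_p}(\mathfrak A^{-1})^+/p$ is almost zero in degrees less than $d$.
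\end{theorem}

\begin{theorem}\label{thm-kodaira}
Let $\fF$ be a standard model, and take a tower as in Lemma \ref{lem-model}. For every ample line bundle $\cL$ on $\fF$ and all $n\ge1$, the groups $H^{<d}(\cS_\infty,(\cL^{-1})^+/p^n)$ are almost zero.
\end{theorem}

\begin{proof}
Say that a vector bundle $\cE$ on $\fF$ is \emph{good} if $H^{<d}(\cS_\infty,\cE^+/\pi)$ is almost zero for a nonzero nonunit $\pi\in\cO_C$. This does not depend on $\pi$. Indeed, $\cE^+/\pi^e$ is a successive extension of copies of $\cE^+/\pi$, so the two sheaves have the same lowest degree of cohomology that is not almost zero.

First we treat powers of $\omega$. By semiampleness, $\fL^m=\phi^*\mathfrak A$ for some $m\ge1$, where
\[
 \phi\colon\fY\to\fY^*=\operatorname{Proj}\bigoplus_{e\ge0}H^0(\fY,\fL^e)
\]
and $\mathfrak A$ is ample. The scheme $\fY^*$ is a flat projective model of the minimal compactification, and $\phi$ is an isomorphism over $\Sh_K$ \cite[Prop.~3.3.5]{LP}. Let $j$ and $j^*$ be the inclusions of $\Sh_K$ in the toroidal and minimal compactifications. For $K'\subset K$, let $\mathbb L$ be the direct image of $\mathbb F_p$ along $\Sh_{K'}\to\Sh_K$.

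By purity \cite[Prop.~2.2.1]{LP} and the projection formula, the Kummer \'etale cohomology of $\cS_{K'}$ with coefficients in $(\fL^{-me})^+/p$ is the \'etale cohomology of $\cS_K$ with coefficients in $(Rj_*\mathbb L)^{\mathrm{an}}\otimes(\fL^{-me})^+/p$. Now apply the primitive comparison theorem \cite[Thm.~3.13]{Sch13} and Huber's comparison theorem \cite[Thm.~3.8.1]{Hub} to the proper map $\phi$. They show that the derived direct image of this complex is almost isomorphic to
\[
 (R(j^*)_*\mathbb L)^{\mathrm{an}}\otimes(\mathfrak A^{-e})^+/p.
\]
Theorem \ref{thm-bhatt} applies to the latter. Passing to the colimit over $K'$, we see that $\omega^{-me}$ is good for all $e\ge1$. We may assume that $\omega^m$ is very ample.

Now let $\cL$ be any ample bundle, and let $q$ be a large power of $p$. By Serre vanishing, the Castelnuovo--Mumford regularity of $\cL^q$ with respect to $\omega^m$, on the special fiber of $\fF$, tends to $-\infty$ with $q$. By \cite[Cor.~3.2]{Ara}, there is then an exact sequence on the special fiber
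\[
 \mathcal P_d\to\dots\to\mathcal P_0\to\cL^q\to0,
\]
where each $\mathcal P_j$ is a sum of bundles $\omega^{me}$ with $e\ge1$. It is locally split. Dualize it and pull it back to $\hO^+/\varpi$, where $\varpi$ is a uniformizer of $F$. This gives the first $d+1$ terms of a right resolution of $(\cL^{-q})^+/\varpi$ by sheaves with almost no cohomology below degree $d$. So $\cL^{-q}$ is good.

Finally, log affinoid perfectoid objects form a basis of the site. Hence $s\mapsto s^q$ is an isomorphism of abelian sheaves
\[
 (\cL^{-1})^+/\varpi^{1/q}\xrightarrow{\ \sim\ }(\cL^{-q})^+/\varpi.
\]
It is semilinear for the $q$-th power map on scalars, so it preserves almost vanishing. Therefore $\cL^{-1}$ is good.
\end{proof}

\begin{corollary}\label{cor-kodaira}
There is a tower on which $H^{<d}(|\cS_\infty|,\cO^\la\otimes\cL_\nu^{-1})=0$ for every ample weight $\nu$.
\end{corollary}

\begin{proof}
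Take a tower as in Lemma \ref{lem-model} for $\fF_0$, with $K_p$ mapping into $\mathcal G(\cO_F)$. The bundle $\cL_\nu$ extends to an ample bundle on $\fF_0$, and $\cE=\cL_\nu^{-1}\otimes H^0(\fF_0,\cL_\nu)$ is $\mathcal G$-equivariant. Let $\mathscr C_r^\circ$ be the unit ball of $\mathscr C_r$. The Hochschild--Serre spectral sequence computes the cohomology of $(\mathscr C_r^\circ/p)\otimes\cE^+/p$ on $\cS_K$ from the groups
\[
 H^a\bigl(\widetilde K_p,(\mathscr C_r^\circ/p)\otimes H^b(\cS_\infty,\cE^+/p)\bigr).
\]
By Theorem \ref{thm-kodaira}, it is almost zero below degree $d$. The same then holds modulo $p^n$ and in the derived limit over $n$. Invert $p$, take the colimit over $r$, and apply Theorem \ref{thm-known}(4).
\end{proof}

\subsection{A Lefschetz theorem for Schubert varieties}

Fix $i<d$. Let $N^-$ be the unipotent radical of the parabolic opposite to $P$. The Bruhat cells of $\fF_0$ are the $BvP/P$, with $v\in\mathcal G(\cO_F)$ normalizing $H$. Let $\mathfrak U\subset\fF_0$ be the union of the open subschemes $vN^-P/P$ over the cells of dimension at most $i$. Each $vN^-P/P$ contains the opposite cell through $vP$, which has dimension $d-\dim(BvP/P)$. Hence
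\begin{equation}\label{eq-dim}
 \text{the complement of $\mathfrak U$ in the special fiber has dimension at most $d-i-1$.}
\end{equation}

Let $\chi$ be a cocharacter of $H$ that is positive on the roots not occurring in $B$, and put $t=\chi(p)$. Let $\mathcal I$ be the ideal sheaf of the closure of $\Fl_{\le i}$ in $\fF_0$. Let $\mathcal U\subset\Fl^{\mathrm{an}}$ be the set of points specializing into $\mathfrak U$.

\begin{lemma}\label{lem-contract}
On $t^n\mathcal U$, the ideal $\mathcal I\cO^+$ is contained in $p^n\cO^+$.
\end{lemma}

\begin{proof}
Let $y$ be a point of $t^n\mathcal U$ with values in a valued field $(k,k^+)$. Then $y=t^nuvP$, where $\dim(BvP/P)\le i$ and $u\in(vN^-v^{-1})(k^+)$. Write $u=u_-u_+$, where $u_+\in B(k^+)$ and $u_-$ is a product of elements of root groups not in $B$. Then
\[
 y=(t^nu_-t^{-n})\,z,\qquad z=t^nu_+vP\in\Fl_{\le i}(k).
\]
The element $t^nu_-t^{-n}\in\mathcal G(k^+)$ is trivial modulo $p^n$. So $y$ and $z$ are congruent modulo $p^n$ in $\fF_0(k^+)$, and $\mathcal I$ vanishes at $z$.
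\end{proof}

Let $\mathcal J^+\subset\hO^+$ be the ideal sheaf on $|\cS_\infty|$ generated by $\mathcal I$. Then $\mathcal J=\mathcal J^+[1/p]$ is the ideal of $\hO$ generated by the equations of $\Fl_{\le i}$.

\begin{theorem}\label{thm-lefschetz}
For every tower, the map $H^i(|\cS_\infty|,\mathcal J)\to H^i(\cS_\infty,\hO)$ is zero.
\end{theorem}

\begin{proof}
Cohomology on a spectral space commutes with inverting $p$. So it suffices to consider a class $c\in H^i(|\cS_\infty|,\mathcal J^+)$. Let $c_n$ be its image in $H^i(\cS_\infty,\hO^+/p^n)$. Since $\tH^i\ho\cO_C$ is $p$-adically separated, Theorem \ref{thm-known}(2) reduces us to showing that each $c_n$ is almost zero.

Fix $n$, and let $\mathcal T=\pi_\HT^{-1}(t^n\mathcal U)$. By Lemma \ref{lem-contract}, $c_n|_{\mathcal T}=0$. By Theorem \ref{thm-known}(2), we may replace the tower by any dominating one. We choose one as in Lemma \ref{lem-model} for the standard model $\fF=t^n\fF_0$.

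By \eqref{eq-dim} and prime avoidance, there are $e\ge1$ and sections $f_1,\dots,f_{d-i}$ of $\omega^e$ on $\fF$ whose common zeros in the special fiber all lie in $t^n\mathfrak U$. Let $\mathcal K$ be the pullback to $\hO^+/p^n$ of their Koszul complex, placed in degrees $[-(d-i),0]$. Its term in degree $0$ is $\hO^+/p^n$. The other terms are sums of sheaves $(\omega^{-ej})^+/p^n$ with $j\ge1$, and they lie in degrees at least $i-d$. By Theorem \ref{thm-kodaira}, the quotient $\mathcal K/(\hO^+/p^n)$ has almost no cohomology below degree $i$. Hence
\[
 H^i(\cS_\infty,\hO^+/p^n)\to H^i(\cS_\infty,\mathcal K)
\]
is almost injective.

The complex $\mathcal K$ is acyclic above the open subset of the special fiber where some $f_j$ is nonzero. That open subset and $t^n\mathfrak U$ cover the special fiber. By Mayer--Vietoris, $H^i(\cS_\infty,\mathcal K)\cong H^i(\mathcal T,\mathcal K)$. Since $c_n|_{\mathcal T}=0$, the class $c_n$ is almost zero.
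\end{proof}

\section{Ideals and translation functors}\label{sec-lie}

\subsection{The size of the ideals}

Let $\mathfrak a_i$ be the two-sided ideal of $U(\fg)$ generated by $\cR_i\cap U(\fg)$.

\begin{proposition}\label{prop-size}
Let $k=d-i\ge1$. The zero set of $\gr\mathfrak a_i$ lies in $\fg_{\ge k}$. Moreover,
\[
 \dim\fg_{\ge k}\le\dim\fg-3k,\qquad \dim Z_\fg/(\mathfrak a_i\cap Z_\fg)\le\dim\VZ_k.
\]
\end{proposition}

\begin{proof}
The right module $U(\fg)/(\cR_i\cap U(\fg))$ embeds in $H^0(\Fl_{\le i},\cD|_{\Fl_{\le i}})$. For the induced filtration, its associated graded embeds in the ring of functions on
\[
 \{(x,\xi):x\in\Fl_{\le i},\ \xi\in\fp_x\}.
\]
This variety is proper over $\fg$. So the filtration is good, and the associated variety of the module lies in $\bigcup_{x\in\Fl_{\le i}}\fp_x$. Associated varieties do not depend on the good filtration, and two-sided ideals are stable under $G(C)$. Hence, if $\xi$ is a zero of $\gr\mathfrak a_i$, then $\Fl^\xi$ meets every translate of $\Fl_{\le i}$. Kleiman's transversality theorem gives $\dim\Fl^\xi\ge k$.

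Since $\fn$ is abelian, $\Fl\times\Fl$ is a spherical variety \cite{Lit}. Thus $G_C$ has finitely many orbits on $\Fl^3$. Over each orbit, the variety
\[
 \{(x,y,z,\xi):\xi\in\fp_x\cap\fp_y\cap\fp_z\}
\]
is the bundle of Lie algebras of stabilizers, so it has dimension $\dim\fg$. Its fibers over $\fg_{\ge k}$ have dimension at least $3k$. This proves the first inequality.

Complete reducibility gives $\gr(\mathfrak a_i\cap Z_\fg)=(\gr\mathfrak a_i)^G$. So $\dim Z_\fg/(\mathfrak a_i\cap Z_\fg)$ is at most the dimension of the image of $\fg_{\ge k}$ in $\fg/\!/G$. As $\fg_{\ge k}$ is closed, this is the image of its semisimple elements. Let $\xi$ be one, with centralizer $\fl$. After conjugation, $\xi\in\fh$ and the base point lies on a component of $\Fl^\xi$ of maximal dimension. That component has dimension $\dim(\fl\cap\fn)$. So $\xi$ is central in a Levi subalgebra with $\dim(\fl\cap\fn)\ge k$, which proves the second inequality.
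\end{proof}

\subsection{Explicit elements}

Suppose that $\Fl=\prod_\tau\PP^{n_\tau}$. Fix a factor $\PP^n$, viewed as the space of lines in $V=C^{n+1}$, with base point $[e_1]$ and with $B$ upper triangular. Let $E=(E_{ab})$ be the matrix whose entries are the images of the matrix units in $\mathfrak{sl}_{n+1}$. Let $\theta\in Z_\fm$ be the image of $E_{11}$. The \emph{Capelli minors} of size $r$ are
\[
 \sum_{\sigma\in S_r}\operatorname{sgn}(\sigma)\,(E-z)_{a_1b_{\sigma(1)}}(E-z+1)_{a_2b_{\sigma(2)}}\cdots(E-z+r-1)_{a_rb_{\sigma(r)}}.
\]
They are alternating in the $a_j$ and in the $b_j$, and they define an equivariant map
\[
 D_r(z)\colon\textstyle\bigwedge^rV\otimes\bigwedge^rV^*\to U(\fg)[z].
\]
The minor $\Capelli(z)$ of size $n+1$ is central. At an infinitesimal character $\lambda$, its roots are the coordinates of $\lambda$, up to a common shift. See \cite[Secs.~1.6 and 7.1]{Mol}. We take the minor of size $0$ to be $1$.

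\begin{proposition}\label{prop-capelli}
Let $0\le r_\tau\le n_\tau$ and $\sum_\tau r_\tau>i$. For each $\tau$, take any Capelli minor of size $r_\tau$ of the $\tau$-th factor, evaluated at $z=\theta_\tau$. Then their product lies in the two-sided ideal of $\tU$ generated by $\cR_i$.
\end{proposition}

\begin{proof}
At $x=[e_1]$ we have $1\cdot(E-\theta)_{1b}=0$ in $\Delta_x$ for all $b$. So every minor with $a_1=1$ kills $1\in\Delta_x$. By equivariance, for any line $x$, the element $D_r(\theta)(\alpha\otimes\beta)$ kills $1\in\Delta_x$ whenever $\alpha\in x\wedge\bigwedge^{r-1}V$. For $\alpha=e_1\wedge\dots\wedge e_r$, this holds at every point of the Schubert variety $\PP^{r-1}$.

If $x=(x_\tau)\in\Fl_{\le i}$, then $x_\tau\in\PP^{r_\tau-1}$ for some $\tau$ with $r_\tau\ge1$. Minors from different factors commute. So the products in which the $\tau$-th minor has rows $1,\dots,r_\tau$ lie in $\cR_i$, whatever their columns are. Their conjugates span all the products in the statement.
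\end{proof}

\begin{example}
Let $G=\mathrm{GSp}_{2g}$, and let $x_0$ be the Lagrangian fixed by $B$. Then $U(\fn_{x_0})$ is the ring of polynomial functions on the quadratic forms on $x_0$. Suppose that $i<r(r+1)/2$. For $x\in\Fl_{\le i}$, the subspace $x\cap x_0$ has codimension at most $r-1$ in $x_0$, and $\Sym^2(x\cap x_0)\subset\fn_x$. A quadratic form vanishing on such a subspace has rank at most $2r-2$. So all minors of size $2r-1$ of the generic symmetric matrix lie in $\cR_i$.
\end{example}

\subsection{Translation functors}

In this subsection, sheaves are taken in the Zariski topology of $\Fl$.

\begin{proposition}\label{prop-walls}
Let $\lambda\in\fh^*$, and let $\nu$ be an ample weight with $(\lambda-\nu,\beta^\vee)\neq0$ for all $\beta\in\Psi$. Let $a$ be the cardinality appearing in \eqref{eq-delta}. Suppose that $\cM\in D^+(\cD)$ satisfies $H^{<d}(\Fl,\cM\otimes\cL_\nu^{-1})=0$. Then, for $j<d-a$, the group $H^j(\Fl,\cM)$ is annihilated by an element of $Z_\fm$ that does not vanish at $\lambda$.
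\end{proposition}

We first set up the functors. Chambers will refer to the roots $\alpha$ with $(\lambda,\alpha^\vee)\in\Z$. Each chamber contains points of $\lambda+\Lambda$. So does the interior of each of its walls, because every coroot maps $\Lambda$ onto $\Z$.

For $\kappa\in\lambda+\Lambda$, let $R_\kappa$ be the completion of $Z_\fm$ at $\kappa$. A \emph{$\kappa$-module} is a module over $\cD\otimes_{Z_\fm}R_\kappa$. Let $\cN$ be a $\kappa$-module, and let $\cY$ be the bundle attached to a representation $Y$ of the Levi subgroup. Then $\cY\otimes\cN$ is a $\cD$-module under the diagonal action. By Kostant's theorem \cite[Thm.~2.5]{BG}, $Z_\fm$ acts on it through a finite $R_\kappa$-algebra, whose closed points are among the $\kappa+\eta$ with $\eta$ a weight of $Y$. So $\cY\otimes\cN$ is a finite direct sum of $\kappa'$-modules $(\cY\otimes\cN)_{\kappa'}$. We put
\[
 T_\kappa^{\kappa'}\cN=(\cY\otimes\cN)_{\kappa'},
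\]
where $Y$ is irreducible with extremal weight $\kappa'-\kappa$. These functors are exact, and we apply them termwise to bounded below complexes.

We will use Jantzen's lemma \cite[2.9]{Jan}, for both $\fg$ and $\fm$. For $\fg$ it says the following. Suppose that $\kappa$ and $\kappa'$ lie in the closure of one chamber, and that $V$ is irreducible with extremal weight $\kappa'-\kappa$. Then the weights $\eta$ of $V$ satisfy
\begin{equation}\label{eq-jantzen}
 \kappa+\eta\in W_\fg\kappa'\iff\eta\in\Stab_{W_\fg}(\kappa)\cdot(\kappa'-\kappa).
\end{equation}

\begin{lemma}\label{lem-compose}
Suppose that $\kappa$ lies in a chamber for $\fm$ whose closure contains $\kappa_0$ and $\kappa'$. Then $T_\kappa^{\kappa'}T_{\kappa_0}^\kappa$ is a nonempty direct sum of copies of $T_{\kappa_0}^{\kappa'}$.
\end{lemma}

\begin{proof}
Both functors are defined by direct summands of Harish-Chandra bimodules of the form $Y\otimes U(\fm)\otimes_{Z_\fm}R_{\kappa_0}$. A morphism between two such bimodules is an invariant element of $\operatorname{Hom}(Y,Y')\otimes U(\fm)\otimes_{Z_\fm}R_{\kappa_0}$. It defines an invariant section of the associated bundle on $\Fl$, and hence a natural transformation of functors on $\kappa_0$-modules. So it suffices to compare the bimodules.

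They are projective, with spaces of morphisms finite over $R_{\kappa_0}$. We may therefore compare them modulo the maximal ideal. By Bernstein--Gelfand \cite[Sec.~3]{BG}, they are then determined by the classes of their values on Verma modules. Let $S=\Stab_{W_\fm}(\kappa_0)$, and consider the Verma module with parameter $w\kappa_0$. By Jantzen's lemma, the composite sends it to the sum of the Verma modules with parameters $ws\kappa'$, for $s\in S$. The functor $T_{\kappa_0}^{\kappa'}$ gives the same sum without repetitions. So the number of copies is $|S\cap\Stab(\kappa')|$.
\end{proof}

For a bounded below complex $\cN$, let $h(\cN)\in\Z\cup\{\infty\}$ be the lowest degree in which $R\Gamma(\Fl,\cN)$ has cohomology.

\begin{lemma}\label{lem-step}
Let $\cN$ be a bounded below complex of $\kappa$-modules, and suppose that $\kappa$ and $\kappa'$ lie in the closure of one chamber for $\fg$.
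\begin{enumerate}
\item If $\Stab_{W_\fg}(\kappa)\subset W_\fm$, then $h(T_\kappa^{\kappa'}\cN)\ge h(\cN)$.
\item Suppose that $\Stab_{W_\fg}(\kappa)=\{1,s_\beta\}$ with $\beta\in\Psi$, and that $(\kappa',\beta^\vee)>0$. Then
\[
 h(T_\kappa^{\kappa'}\cN)\ge\min\bigl\{h(\cN),\ h(T_\kappa^{s_\beta\kappa'}\cN)-1\bigr\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V$ be the irreducible representation of $\fg$ with extremal weight $\kappa'-\kappa$. The Hodge cocharacter defines a $P$-stable filtration of $V$. Refining it, we get a filtration of $V\otimes_C\cN$ with graded pieces $\cY\otimes\cN$, where $Y$ runs over the constituents of $V$ for the Levi subgroup. On each piece, $Z_\fg$ acts through $Z_\fm$. Hence $Z_\fg$ acts on $V\otimes\cN$ through a finite $R_\kappa$-algebra.

Let $\cN'$ be the direct summand supported at $W_\fg\kappa'$, viewed as a complex of abelian sheaves. Since $R\Gamma(V\otimes\cN)=V\otimes R\Gamma(\cN)$, we have $h(\cN')\ge h(\cN)$. The graded pieces of $\cN'$ are the $(\cY\otimes\cN)_{\kappa+\eta}$, with $\eta$ a weight of $Y$ as in \eqref{eq-jantzen}. These weights are extremal in $V$. So they have multiplicity one and are extremal in $Y$.

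In case (1), they are all conjugate under $\Stab_{W_\fm}(\kappa)$, so $\cN'=T_\kappa^{\kappa'}\cN$. In case (2), there are two of them, and they differ by $(\kappa',\beta^\vee)\beta$. The roots of $\fn$ are the negatives of those in $\Psi$, so the lower weight gives the subobject. We get an exact sequence
\[
 0\to T_\kappa^{s_\beta\kappa'}\cN\to\cN'\to T_\kappa^{\kappa'}\cN\to0,
\]
and the inequality follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-walls}]
Put $\kappa_0=\lambda-\nu$, and define
\[
 \cN=(\cM\otimes\cL_\nu^{-1})\otimes_{Z_\fm}R_{\kappa_0},\qquad h(\kappa)=h(T_{\kappa_0}^\kappa\cN).
\]
Cohomology on $\Fl$ commutes with flat base change in $Z_\fm$. So $h(\kappa_0)\ge d$. Also, $T_{\kappa_0}^\lambda\cN=\cM\otimes_{Z_\fm}R_\lambda$. We claim that $h(\lambda)\ge d-a$.

Choose a small generic real weight $\epsilon$ with $(\epsilon,\beta^\vee)<0$ for all $\beta\in\Psi$. Let $\mathcal C_-$ and $\mathcal C_+$ be the chambers containing $\kappa_0+\epsilon$ and $\lambda+\epsilon$. No root of $\fm$ separates them, since $\nu$ is $W_\fm$-invariant. A root $\beta\in\Psi$ separates them exactly when it is one of the $a$ roots counted in \eqref{eq-delta}. So there is a gallery from $\mathcal C_-$ to $\mathcal C_+$ that stays in one chamber for $\fm$ and crosses $a$ walls. Each is the wall of some $\beta\in\Psi$, crossed from the negative side to the positive side.

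The stabilizer of $\kappa_0$ is generated by reflections, so it lies in $W_\fm$ by the hypothesis on $\nu$. By Lemma \ref{lem-step}(1), $h\ge d$ at all points of $\lambda+\Lambda$ in $\mathcal C_-$.

Suppose that $h\ge b$ on one chamber of the gallery. By Lemmas \ref{lem-compose} and \ref{lem-step}(1), $h\ge b$ on its closure. In particular, this holds at a point $\kappa$ interior to the next wall, and such a point is regular for $\fm$. Apply Lemma \ref{lem-step}(2) to $T_{\kappa_0}^\kappa\cN$. Together with Lemma \ref{lem-compose}, it gives $h\ge b-1$ on the next chamber. After $a$ steps, we have $h\ge d-a$ on $\mathcal C_+$, and hence on its closure. This proves the claim.

By faithful flatness, for $j<d-a$, each class in $H^j(\Fl,\cM)$ is killed by an element of $Z_\fm$ not vanishing at $\lambda$. To get one element for all classes, apply this to the derived product of copies of $\cM$ indexed by $c\in H^j(\Fl,\cM)$, and to the class $(c)_c$. The product still satisfies the hypothesis.
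\end{proof}

\section{Results for completed cohomology}\label{sec-final}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm-ideal}]
Let $u\in\cR_i$. Its image in $H^0(\Fl,\cD)$ is a section of a vector bundle that vanishes at every point of the reduced subvariety $\Fl_{\le i}$. So it is locally a sum $\sum f_jD_j$, where the $f_j$ vanish on $\Fl_{\le i}$ and $D_j\in\cD$. It follows that $u\colon\cO^\la\to\cO^\la\subset\hO$ takes values in $\mathcal J$. By Theorem \ref{thm-lefschetz}, the composite
\[
 H^i(|\cS_\infty|,\cO^\la)\xrightarrow{\ u\ }H^i(|\cS_\infty|,\cO^\la)\to H^i(\cS_\infty,\hO)
\]
is zero. The second map is injective by Theorem \ref{thm-known}(3), so $u$ acts by zero. The annihilator of a module is a two-sided ideal, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-delta}]
For an ample $\nu$, consider the $\lambda$ for which either $(\lambda-\nu,\beta^\vee)=0$ for some $\beta\in\Psi$, or the cardinality in \eqref{eq-delta} is at least $k$. They form a finite union of affine subspaces. The set $\Theta_k$ is the intersection of these sets over all $\nu$. By noetherianity it is a finite intersection, so it is again a finite union of affine subspaces.

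Take a tower as in Corollary \ref{cor-kodaira}. Let $\cM\in D^+(\cD)$ be the derived direct image of $\cO^\la$ on the Zariski site of $\Fl$. Then $H^j(\Fl,\cM)=\tH^{j,\la}_C$. By the projection formula, $\cM$ satisfies the hypothesis of Proposition \ref{prop-walls} for every ample $\nu$. So a point $\lambda$ with $\delta(\lambda)<k$ is not in the support of $\tH^{d-k,\la}_C$. The theorem follows from the Nullstellensatz.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor-size}]
Parts (1) and (2) follow from Theorem \ref{thm-ideal} and Proposition \ref{prop-size}.

The passage from (1) to (3) is standard; compare \cite{DPS,Pan26}. We may assume that $K_p$ is uniform. Let $A=\Z_p[[K_p]][1/p]$, and let $M$ be the dual of $\tH^{d-k}[1/p]$. Its codimension is its grade, the least $j$ with $\operatorname{Ext}^j_A(M,A)\ne0$. Let $D_r$ be the Banach completions of the distribution algebra of $K_p$. They are Auslander regular and flat over $A$, and the grade of $M$ equals that of $M_r=D_r\otimes_AM$ for $r$ close to $1$ \cite[Secs.~4, 5 and 8]{ST}. For a sequence of radii tending to $1$, they are also flat over $U=U(\Lie K_p)$; see \cite[Sec.~10]{AW} and \cite[Sec.~2]{SS}.

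The base change of $M$ to the distribution algebra is dual to the space of locally analytic vectors \cite[Thm.~7.1]{ST}. By (1), it is annihilated by a two-sided ideal $\mathfrak b\subset U$ whose associated variety has codimension at least $3k$. Thus $U/\mathfrak b$ has grade at least $3k$ over $U$. By flatness, the same holds for $D_r/D_r\mathfrak b$ over $D_r$. The module $M_r$ is a quotient of a finite sum of copies of $D_r/D_r\mathfrak b$. By Auslander regularity, its grade is at least $3k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-proj}]
Put $i=d-k$. The Capelli minors of size one span a space containing $\mathfrak{sl}_{n_\tau+1}$. So the second assertion follows from Theorem \ref{thm-ideal} and Proposition \ref{prop-capelli}.

For the first, let $0\le j\le n+1-r$. Expand $\Capelli(\theta+j)$ along its rows $j+1,\dots,j+r$. This shows that it lies in the two-sided ideal generated by the Capelli minors of size $r$ at $\theta$. Also, $\Capelli(\theta)$ is zero in $\cD$, by the first paragraph of the proof of Proposition \ref{prop-capelli} with $r=n+1$.

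Let $\lambda$ be a point of the support in $\Spec Z_\fm$. For each $\tau$, let $k_\tau\in[0,n_\tau]$ be maximal such that $\Capelli_\tau$ vanishes at $\theta_\tau,\theta_\tau+1,\dots,\theta_\tau+k_\tau$ when specialized at $\lambda$. Put $r_\tau=n_\tau-k_\tau$. If $\sum r_\tau>i$, then Theorem \ref{thm-ideal} and Proposition \ref{prop-capelli} show that
\[
 \prod_{r_\tau\ge1}\Capelli_\tau(\theta_\tau+k_\tau+1)
\]
annihilates $\tH^{i,\la}_C$. But this element does not vanish at $\lambda$. Hence $\sum k_\tau\ge d-i=k$.

The $\tau$-component of $\lambda$ has $k_\tau+1$ coordinates in arithmetic progression with difference $1$. So the image of $\lambda$ lies in $\VZ_k$, by taking $[\fl,\fl]=\prod\mathfrak{sl}_{k_\tau+1}$. Since $Z_\fm$ is finite over $Z_\fg$, these images make up the support in $\Spec Z_\fg$.
\end{proof}

\end{document}
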